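\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newcommand{\ult}{\operatorname{ult}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\On}{\mathrm{Ord}}
\newcommand{\re}{{\restriction}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{How to lose a simple iteration game}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}

\noindent
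From a Woodin limit of Woodin cardinals we construct a normal, non-overlapping, plus-2 iteration tree of length $\omega$ on $V$ with no wellfounded branch. Thus the Strategic Branch Hypothesis fails at the first limit round of the iteration game, and the first open problem of Andretta and Steel has a negative answer. In fact, the wellfounded branches of such a tree can be made to correspond to any given set of reals.

\section{Introduction}

The comparison of inner models depends on finding wellfounded branches through iteration trees. Martin and Steel \cite{IT} proved that a countable tree has a maximal wellfounded branch in two situations: when it is built on a countable elementary submodel of some $V_\eta$, and when it is built on $V$ from $2^{\aleph_0}$-closed extenders. For general trees on $V$ they proposed three hypotheses. The Unique Branch Hypothesis (UBH) says that there is at most one cofinal wellfounded branch, and the Cofinal Branch Hypothesis (CBH) that there is at least one. The Strategic Branch Hypothesis (SBH) asks only for a method of choosing branches that never leads to a dead end. Andretta and Steel \cite{AS} obtained approximations to SBH for countable models. Their Open problem 1 asks whether every countable tree on $V$ itself has a maximal wellfounded branch, and singles out the case of length $\omega$.

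Since then, Neeman \cite{Nee} has proved enough iterability to construct inner models with a Woodin limit of Woodin cardinals. In the opposite direction, Woodin \cite{SEM} refuted UBH and CBH from a supercompact cardinal, and Neeman and Steel \cite{NS} did so from slightly less than a cardinal strong past a Woodin. Those failures of CBH come from choosing badly, infinitely often, between wellfounded branches. A strategy is free to make other choices, so they settle neither SBH nor the problem of \cite{AS}. It is also known that canonical models with Woodin cardinals need not be iterable from their own point of view \cite[Lemma 1.1]{SS}, but the trees responsible for this are uncountable. As far as we know, no failure of SBH at a countable length has been found before.

We show that SBH fails at the first opportunity. If there is a Woodin limit of Woodin cardinals, then there is a tree of length $\omega$ on $V$ all of whose branches are illfounded (Corollary \ref{sbh}). The hypothesis follows from a measurable Woodin cardinal, hence from a superstrong one. So SBH, as formulated in \cite{AS}, is refuted by the cardinals whose inner models it was meant to provide. More generally, for one fixed tree ordering, we can prescribe at will which of continuum many branches are wellfounded (Theorem \ref{main}).

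The results are stated in \S2, and \S3 collects the background. The proof occupies \S\S4, 5 and 6. From \cite{SEM} and \cite{NS} we take the idea of opening with a single extender that is not countably closed, so that the rest of the tree need not belong to the model it is built on. The trees of \S4 are a version of those in the Martin--Steel proof of projective determinacy \cite{PD}. The new point is the construction of the first extender. Its ultrapower contains a separate witness to the illfoundedness of each branch, although in $V$ no such collection of witnesses can exist.

Every extender after the first is as strong as its length, which is inaccessible. The lack of closure of the first one cannot be avoided. In particular we do not refute the restriction of SBH to closed extenders, or the iterability of countable submodels of $V_\eta$, and these are the forms used in constructions with full background extenders.

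We assume familiarity with extenders, iteration trees and homogeneous trees. No fine structure is used.

\section{Iteration games}

We use the full iteration game $\mathcal{IG}(V,\nu)$ in the form given in \cite[\S2]{AS}. The players build an iteration tree with $M_0=V$. At round $\alpha+1$, player $I$ chooses an ordinal $\rho_\alpha$, larger than the earlier ones, and an extender $E_\alpha$ that is $\rho_\alpha+2$ strong in $M_\alpha$. The extender is applied to $M_\beta$, for the least $\beta$ with $\crit(E_\alpha)\le\rho_\beta$. At a limit round below $\nu$, player $II$ must produce a cofinal wellfounded branch. Player $II$ loses if there is none, or if an ultrapower is illfounded. The trees arising in this way are the normal plus-2 trees, and SBH says that $II$ has a winning strategy for every $\nu$. A tree is {\em non-overlapping\/} if, along each branch, the critical point of each extender exceeds the lengths of the earlier ones. All our extenders are short.

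We shall use the following case of Theorem 5.6 of \cite{IT}.

\medskip\noindent
{\bf Theorem A} (Martin--Steel). {\em A plus-2 iteration tree of length $\omega$ on $V$, whose extenders have $2^{\aleph_0}$-closed ultrapowers in the models from which they are taken, has a cofinal wellfounded branch.}
\medskip

One tree ordering will serve throughout.

\begin{definition}
List $2^{<\omega}$ as $t_0,t_1,t_2,\dots$, first by length and then lexicographically. Put $o(0)=0$ and $o(k)=2k-1$ for $k>0$. The tree ordering $T$ on $\omega$ is given as follows. For $k>0$, the immediate predecessor of $2k$ is $2k-2$, and the immediate predecessor of $o(k)$ is $o(l)$, where $t_l$ is $t_k$ without its last digit.
\end{definition}

Every node has at least one and at most three immediate successors. The maximal branches are all infinite. They are the {\em even branch\/} $\{0,2,4,\dots\}$ and the branches
$$b_y=\{o(k)\mid t_k\subset y\},\qquad y\in2^\omega .$$

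\begin{definition}
An extender $E$ is {\em nice\/} if $\lh(E)$ is inaccessible and $V_{\lh(E)}\subseteq\ult(V,E)$. A {\em nice tree\/} is an iteration tree, ordered by $T$ or by an initial segment of $T$, such that
\begin{enumerate}
\item each $E_n$ is nice in $M_n$, and the lengths $\lambda_n=\lh(E_n)$ increase;
\item if $E_n$ is applied to $M_m$, then $\lambda_{m-1}<\crit(E_n)<\lambda_m$, where $\lambda_{-1}=0$.
\end{enumerate}
It is {\em above\/} $\beta$ if all its critical points exceed $\beta$. An infinite nice tree on an inner model is not required to belong to that model.
\end{definition}

\begin{theorem}\label{main}
Suppose there is a Woodin limit of Woodin cardinals, and let $A\subseteq2^\omega$. There are an extender $F$, with wellfounded ultrapower $N=\ult(V,F)$, and a nice tree $\cS$ of length $\omega$ on $N$ such that
\begin{enumerate}
\item $F$ is $\crit(F)+\omega$ strong, and $\cS$ is above $\lh(F)$;
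\item the wellfounded branches of $\cS$ are exactly the $b_y$ with $y\in A$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{sbh}
Suppose there is a Woodin limit of Woodin cardinals. Then there is a normal, non-overlapping, plus-2 iteration tree of length $\omega$ on $V$ with no maximal wellfounded branch. Hence $I$ has a winning strategy in $\mathcal{IG}(V,\omega+1)$, and SBH is false.
\end{corollary}

\begin{proof}
Take $A=\emptyset$. Player $I$ opens with $F$ and the ordinal $\crit(F)$, and then plays the extenders of $\cS$ in order. With the $m$th of them goes the largest critical point of an extender applied to the $m$th model of $\cS$. This ordinal lies strictly between $\lambda_{m-1}$ and $\lambda_m$, and above $\lh(F)$. So the moves are legal, and the resulting tree is $F$ followed by $\cS$. Player $II$ has no move at round $\omega$.
\end{proof}

\noindent{\bf Remarks.}
\begin{enumerate}
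\item When $A=\emptyset$, the model $N$ is not closed under $\omega$-sequences. Otherwise $\cS\in N$, and Theorem A would fail in $N$.
\item Take an elementary submodel of a suitable $V_\eta$ containing the tree, all reals, and a witness to the illfoundedness of each branch. It can have size $2^{\aleph_0}$, and its collapse carries a tree of length $\omega$ with no wellfounded branch. So the branch existence theorem for countable submodels \cite[Theorem 4.3]{IT} does not extend to submodels of size $2^{\aleph_0}$.
\end{enumerate}

Here is the plan of the proof for $A=\emptyset$. Let $s:\xi^\omega\to2^\omega$ be a function with a homogeneously Suslin graph. In \S4 we attach to each $z\in\xi^\omega$, continuously, a nice tree whose only wellfounded branch is $b_{s(z)}$. We would like to use a $z$ such that $s(z)\ne v$ for every real $v$. There is no such $z$ in $V$. We look instead for a wellfounded ultrapower $N$, and a sequence $z\notin N$ whose finite initial segments are in $N$, together with a witness to ``$s(z)\ne v$'' of the same kind for each $v$.

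To build $N$ we have only to specify the types of the finite pieces of these objects. By homogeneity there is a canonical choice for the joint type of $z\re n$ and finitely many witnesses, and it depends only on $s$ and $z\re n$. In \S5 we find one sequence of such types that is compatible with every value of $s(z)$. Now wellfoundedness is tested on countable subsets. A countable part of $N$ excludes only countably many values, so it can be realized in an ultrapower of $V$ by using a value not yet excluded. This is done in \S6.

\medskip\noindent
{\bf Open problem:} What is the consistency strength of the existence of a tree of length $\omega$ on $V$ without wellfounded branches? Does the hypothesis of \cite{NS} suffice?

\section{Preliminaries}

From now on $\Omega$ is a Woodin limit of Woodin cardinals.

We use the following basic facts about a nice tree on $V$ above an infinite $\beta$; see \cite{IT} or \cite{Hand}. Its models are closed under $\beta$-sequences, and extending a finite tree by one step according to the rules always gives a wellfounded model. For $m\le n$, the models $M_m$ and $M_n$ have the same $V_{\lambda_m}$. If $E_n$ is applied to $M_m$, then $i_{m,n+1}$ agrees on $V_{\crit(E_n)+1}$ with the ultrapower embedding of $M_n$ by $E_n$. Theorem A applies to infinite nice trees on $V$.

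Let $\cZ$ be a tree of finite sequences, and $[\cZ]$ its set of infinite branches. A {\em family\/} on $\cZ$ is a function $\Phi$ assigning to each $p\in\cZ$ a nice tree on $V$ with $|p|$ extenders, so that $\Phi(q)$ extends $\Phi(p)$ when $p\subseteq q$. For $z\in[\cZ]$ put $\Phi(z)=\bigcup_n\Phi(z\re n)$. Given a branch $b$ of $T$, let $M^b_p$ be the last model of $\Phi(p)$ with index in $b$, and let $i^b_{p,q}:M^b_p\to M^b_q$ be the tree embedding. Then $b$ is illfounded in $\Phi(z)$ if and only if there are ordinals $\alpha_n$ with
\begin{equation}\label{ill}
i^b_{z\re n,z\re(n+1)}(\alpha_n)>\alpha_{n+1}\qquad\text{for all }n .
\end{equation}
[To turn infinitely many strict inequalities into a strict inequality at every step, multiply the ordinals by $\omega$ on the left and add suitable integers.]

The next lemma says that these ordinals can be chosen continuously. Its proof is the usual way of exploiting closure, going back to \cite{IT}.

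\begin{lemma}\label{uniform}
Let $\kappa$ be inaccessible, $\cZ\in V_\kappa$, and $\Phi$ a family on $\cZ$ above $\kappa$. Suppose $b$ is illfounded in $\Phi(z)$ for every $z\in[\cZ]$. Then there are ordinals $\alpha_p$, for $p\in\cZ$, such that $i^b_{p,q}(\alpha_p)>\alpha_q$ whenever $p\subsetneq q$.
\end{lemma}

\begin{proof}
We omit the superscript $b$. For each $z\in[\cZ]$ choose ordinals $\alpha^z_n$ as in (\ref{ill}), and let $\theta$ exceed all of them. Write $[p]=\{z\in[\cZ]\mid p\subset z\}$. Let $W$ consist of all $(p,\seq{g_0,\dots,g_{|p|}})$ such that $p\in\cZ$, $g_k:[p\re k]\to\theta$, and $g_{k+1}(z)<g_k(z)$ whenever both are defined. Ordered by extension, $W$ is wellfounded: an infinite chain would give a $z\in[\cZ]$ with $g_0(z)>g_1(z)>\cdots$.

Define $f_p$ on $[p]$ by $f_p(z)=\alpha^z_{|p|}$. By closure $f_p\in M_p$. The embeddings are the identity on $V_\kappa$, so
$$u_p=\big(p,\seq{i_{p\re k,p}(f_{p\re k})\mid k\le|p|}\big)\in i_{\emptyset,p}(W).$$
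If $p\subsetneq q$, then $u_q$ properly extends $i_{p,q}(u_p)$. Let $\alpha_p$ be the rank of $u_p$ in $i_{\emptyset,p}(W)$.
\end{proof}

A {\em measure\/} is a countably complete ultrafilter, possibly principal. A {\em tower\/} is a sequence of measures $m_n$ on $K^n$, for some set $K$, each projecting to the earlier ones. It is {\em wellfounded\/} if the direct limit of its ultrapowers is. Equivalently, whenever $X_n\in m_n$ for all $n$, there is a $w\in K^\omega$ with $w\re n\in X_n$ for all $n$.

A {\em system\/} on $Z$ is a sequence of measures $\seq{m_p\mid p\in Z^{<\omega}}$ such that $\seq{m_{z\re n}\mid n<\omega}$ is a tower for each $z\in Z^\omega$. For a tree $R$ on $Z\times K$ we write $R_p=\{r\mid(p,r)\in R\}$, and $\proj(R)$ for the projection of $[R]$ to $Z^\omega$. The tree is {\em $\beta$-homogeneous\/} if there is a system of $\beta$-complete measures with $R_p\in m_p$ whose tower along every $z\in\proj(R)$ is wellfounded. In that case $\proj(R)$ is exactly the set of $z$ with a wellfounded tower, and it is called {\em $\beta$-homogeneously Suslin}.

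\begin{lemma}\label{product}
Let $C$ be a countable wellordered set, and let $\seq{m^v_n\mid n<\omega}$ be a wellfounded tower for each $v\in C$. For finite $a\subseteq C$ let $m^a_n$ be the iterated product of the $m^v_n$, $v\in a$, with the quantifiers for earlier $v$ outermost. Suppose $X_{n,a}\in m^a_n$ for all $n$ and $a$. Then there are $w_v$, for $v\in C$, such that $\seq{w_v\re n\mid v\in a}\in X_{n,a}$ for all $n$ and $a$.
\end{lemma}

\begin{proof}
Choose $w_v$ by recursion on $v$, subject to the following requirement. For every $n$ and every finite $a\ni v$, the section of $X_{n,a}$ obtained by fixing the coordinates $u\le v$ to be $w_u\re n$ has measure one for the product of the remaining measures. For a given $n$ and $a$, the requirement holds for $m^v_n$-almost every value of $w_v\re n$. This follows from the requirement at the preceding element of $a$, or from $X_{n,a}\in m^a_n$ if there is none. For each $n$, intersect the resulting countably many sets. Since the tower of $v$ is wellfounded, some $w_v$ passes through all the intersections. The requirement at the last element of $a$ is the desired conclusion.
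\end{proof}

We need three more known results. The first is the main theorem of \cite{PD}; see also \cite[\S5]{Hand}. For the second see \cite[\S1.5]{Lar}, and for the third \cite{DMT} or \cite[\S3.3]{Lar}. A tree $R$ on $\omega\times K$ is {\em $\beta$-absolutely complemented\/} if there is a tree $R^*$ such that $\proj(R^*)=\omega^\omega\setminus\proj(R)$ in every generic extension by a poset of size less than $\beta$. A set of reals is {\em universally Baire\/} if for every $\beta$ it is the projection of such a tree.

\medskip\noindent
{\bf Theorem B} (Martin--Steel). {\em Let $\delta$ be Woodin and $Z\in V_\delta$. The complement of a $\delta^+$-homogeneously Suslin subset of $Z^\omega$ is $\beta$-homogeneously Suslin for every $\beta<\delta$.}

\medskip\noindent
{\bf Theorem C} (Woodin). {\em Let $\delta$ be Woodin and $R$ a tree on $\omega\times K$, for any set $K$. There is $\alpha<\delta$ such that, after forcing with $\mathrm{Col}(\omega,\alpha)$, the tree $R$ is $\beta$-weakly homogeneous, and hence $\beta$-absolutely complemented, for every $\beta<\delta$.}

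\medskip\noindent
{\bf Theorem D} (Martin, Steel, Woodin). {\em Suppose there is a proper class of Woodin cardinals. Then every universally Baire set of reals is $\beta$-homogeneously Suslin for all $\beta$. Every set projective in a universally Baire set is universally Baire. Every universally Baire relation on the reals is uniformized by a function with universally Baire graph.}
\medskip

For $Z\in V_\Omega$, let $\Hom(Z)$ be the collection of subsets of $Z^\omega$ that, in $V_\Omega$, are $\beta$-homogeneously Suslin for all $\beta$. These classes contain the closed sets and are closed under continuous preimages. They are closed under countable intersections, by taking product measures as in Lemma \ref{product}, and under complements, by Theorem B in $V_\Omega$. So each $\Hom(Z)$ is a $\sigma$-algebra.

\begin{definition}
$\cH$ is the set of functions $s:\xi^\omega\to2^\omega$, where $\omega\le\xi<\Omega$, such that $\{z\mid s(z)(k)=1\}\in\Hom(\xi)$ for every $k$.
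\end{definition}

If $s\in\cH$, then the graph of $s$ is in $\Hom(\xi\times2)$, each set $\{z\mid s(z)\ne v\}$ is in $\Hom(\xi)$, and $\varphi\circ s\in\cH$ for every continuous $\varphi:2^\omega\to2^\omega$.

\section{Prescribing the wellfounded branch}

\begin{theorem}\label{family}
Let $s\in\cH$ have domain $\xi^\omega$, and let $\xi<\beta<\Omega$. There is a family $\Phi$ on $\xi^{<\omega}$, above $\beta$, such that for every $z\in\xi^\omega$ the only wellfounded branch of $\Phi(z)$ is $b_{s(z)}$.
\end{theorem}

As in \cite{PD}, the models on $b_y$ will carry a witness that $s(z)=y$, and the even models will carry a witness that $s(z)$ has no value at all. A branch that carries a witness to a false statement is illfounded. We need the exact form of the trees, so we give the construction in full. Two decreasing hierarchies of subsets of $V_\delta$ take the place of the One-Step Lemma of \cite{PD}.

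Fix a Woodin cardinal $\delta$ with $\beta<\delta<\Omega$. Fix a tree $R$ projecting to the graph of $s$, homogeneous via $(2^\delta)^+$-complete measures $m_q$. Here $q$ ranges over $(\xi\times2)^{<\omega}$. We let $e$ range over $\xi\times2$ and write $qe$ for $q^\frown\seq e$. Let $[f]_q$ be the ordinal represented by $f:R_q\to\On$ modulo $m_q$. Let $\pi_{q,e}$ be the natural map, which sends $[f]_q$ to $[r\mapsto f(r\re|q|)]_{qe}$.

In this section a {\em pair\/} means a pair $(\mu,B)$ with $\beta<\mu<\delta$ and $B\subseteq V_\mu$. For any set $X$ put $X^e=\{u\mid(e,u)\in X\}$.

\begin{definition}
Let $X,Y\subseteq V_\delta$.
\begin{enumerate}
\item A cardinal $\mu\in(\beta,\delta)$ is {\em $X$-strong\/} if, for arbitrarily large $\lambda<\delta$, there is a nice extender $E$ with critical point $\mu$ and length $\lambda$ such that $i_E(X)\cap V_\lambda=X\cap V_\lambda$.
\item $\Gamma(X)$ is the set of pairs $(\mu,B)$ with the following property. For every $\zeta<\delta$ there are a nice $E\in V_\delta$ with critical point $\mu$, and a pair $(\mu',B')\in i_E(B)$, such that $\zeta<\mu'<\lh(E)$ and $B'\subseteq X$.
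\item $X\lhd Y$ means that $(\mu,X\cap V_\mu)\in Y$ for unboundedly many $\mu<\delta$.
\end{enumerate}
\end{definition}

Since $\delta$ is Woodin, the $X$-strong cardinals are unbounded in $\delta$. Each of them is also $X^e$-strong for every $e$.

\begin{lemma}\label{turn}
If $X\lhd Y$ and $\mu$ is $Y$-strong, then $(\mu,Y\cap V_\mu)\in\Gamma(X)$.
\end{lemma}

\begin{proof}
Given $\zeta$, take $\mu'>\max(\zeta,\beta)$ with $(\mu',X\cap V_{\mu'})\in Y$. Let $E$, of length $\lambda>\mu'$, witness that $\mu$ is $Y$-strong. Then $(\mu',X\cap V_{\mu'})\in Y\cap V_\lambda\subseteq i_E(Y\cap V_\mu)$.
\end{proof}

By recursion on $\eta$ we define subsets $P_\eta(q,r)$ and $Q_\eta(q,\alpha)$ of $V_\delta$, for $r\in R_q$ and $\alpha\in\On$. Write $Q_\eta(q,{<}\alpha)$ for $\bigcup_{\alpha'<\alpha}Q_\eta(q,\alpha')$.
\begin{itemize}
\item $P_\eta(q,r)$ consists of the $(e,(\mu,B))$, with $(\mu,B)$ a pair, such that for every $\eta'<\eta$ there is an $r'\in R_{qe}$ extending $r$ with $(\mu,B)\in\Gamma(P_{\eta'}(qe,r'))$.
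\item $Q_\eta(q,\alpha)$ consists of the pairs $(\mu,B)$ such that, for every $\eta'<\eta$ and every $e$, we have $(\mu,B^e)\in\Gamma\big(Q_{\eta'}(qe,{<}\pi_{q,e}(\alpha))\big)$.
\end{itemize}
These sets decrease as $\eta$ grows. Let $P(q,r)$ and $Q(q,\alpha)$ be their eventual values. Each clause refers to only set many other sets, so by taking $\eta'$ large we obtain:
\begin{itemize}
\item[(P)] If $(e,(\mu,B))\in P(q,r)$, then $(\mu,B)\in\Gamma(P(qe,r'))$ for some $r'\in R_{qe}$ extending $r$.
\item[(Q)] If $(\mu,B)\in Q(q,\alpha)$, then $(\mu,B^e)\in\Gamma\big(Q(qe,{<}\pi_{q,e}(\alpha))\big)$ for every $e$.
\end{itemize}
These two properties keep the construction going. The next lemma gets it started.

\begin{lemma}\label{start}
Let $f:R_q\to\On$, and let $X$ be the value taken by $P_{f(r)}(q,r)$ for $m_q$-almost all $r$. Then $(\mu,X\cap V_\mu)\in Q_\eta(q,[f]_q)$ for every $\eta$ and every $X$-strong $\mu$.
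\end{lemma}

\begin{proof}
The value $X$ exists by the completeness of $m_q$. We argue by induction on $\eta$, for all $q$ and $f$ at once. Fix $\eta'<\eta$ and $e$, and put
$$Y=Q_{\eta'}\big(qe,{<}\pi_{q,e}([f]_q)\big).$$
We must show that $(\mu,X^e\cap V_\mu)\in\Gamma(Y)$. By Lemma \ref{turn} it suffices to prove $Y\lhd X^e$. We show that $(\mu',Y\cap V_{\mu'})\in X^e$ for every $Y$-strong $\mu'$.

Suppose this fails for some $Y$-strong $\mu'$. Then for almost every $r$ there is a $g(r)<f(r)$ such that
\begin{equation}\label{bad}
(\mu',Y\cap V_{\mu'})\notin\Gamma(P_{g(r)}(qe,r'))\quad\text{for all }r'\in R_{qe}\text{ extending }r .
\end{equation}
Set $g(r)=0$ elsewhere. Let $f'(r')=g(r'\re|q|)$, and let $X'$ be the value of $P_{f'(r')}(qe,r')$ for $m_{qe}$-almost all $r'$. The induction hypothesis gives $X'\lhd Q_{\eta'}(qe,[f']_{qe})$. As $[f']_{qe}<\pi_{q,e}([f]_q)$, it follows that $X'\lhd Y$. So $(\mu',Y\cap V_{\mu'})\in\Gamma(X')$ by Lemma \ref{turn}. Since $m_{qe}$ projects to $m_q$, this contradicts (\ref{bad}).
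\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Take $\alpha_0$ with $P_{\alpha_0}(\emptyset,\emptyset)=P(\emptyset,\emptyset)$. The measure $m_\emptyset$ is principal, so Lemma \ref{start} gives a pair
$$(\nu_0,B_0)\in Q(\emptyset,\alpha_0)\quad\text{with}\quad B_0\subseteq P(\emptyset,\emptyset).$$
Put $r_0=\emptyset$. Given $z\in\xi^\omega$, let $q_k=(z\re|t_k|,t_k)$, regarded as an element of $(\xi\times2)^{<\omega}$. The $q_k$ will be fixed by all embeddings of the tree. We write $P^n$, $Q^n$, $R^n$ and $\pi^n$ for the images of $P$, $Q$, $R$ and $\pi$ in $M_n$.

After round $k$ we shall have a nice tree with last model $M_{2k}$, together with $r_k$, $\alpha_k$ and a pair $(\nu_k,B_k)$ such that
$$r_k\in R^{o(k)}_{q_k},\qquad B_k\subseteq P^{o(k)}(q_k,r_k),\qquad(\nu_k,B_k)\in Q^{2k}(q_k,\alpha_k),$$
and $\lambda_{2k-2}<\nu_k<\lambda_{2k-1}$ if $k>0$. This holds for $k=0$. Let $k>0$, and write $q_k=q_le$, where $l<k$. Round $k$ has two steps.

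\smallskip\noindent
$\bullet$ {\bf The odd model.} The embedding $i_{2l,2k-2}$ is the identity or has critical point above $\nu_l$. Hence $(\nu_l,B_l)\in Q^{2k-2}(q_l,i_{2l,2k-2}(\alpha_l))$. Put
$$Y=Q^{2k-2}\big(q_k,{<}\pi^{2k-2}_{q_l,e}(i_{2l,2k-2}(\alpha_l))\big).$$
By (Q) in $M_{2k-2}$, there are a nice extender $E_{2k-2}$ of that model with critical point $\nu_l$, and a pair $(\mu,C)\in i_{E_{2k-2}}(B_l^e)$, such that
$$C\subseteq Y\qquad\text{and}\qquad\max(\nu_0,\lambda_{2k-3})<\mu<\lambda_{2k-2}.$$
Let $M_{2k-1}=\ult(M_{o(l)},E_{2k-2})$. The two ultrapower embeddings agree on $B_l$, so
$$(e,(\mu,C))\in i_{o(l),2k-1}(B_l)\subseteq P^{2k-1}\big(q_l,i_{o(l),2k-1}(r_l)\big).$$

\noindent
$\bullet$ {\bf The even model.} By (P) in $M_{2k-1}$, there is $r_k\in R^{2k-1}_{q_k}$ with
\begin{equation}\label{odd}
i_{o(l),o(k)}(r_l)\subset r_k ,
\end{equation}
and there are a nice extender $E_{2k-1}$ of $M_{2k-1}$ with critical point $\mu$, and a pair $(\nu_k,B_k)\in i_{E_{2k-1}}(C)$, such that $B_k\subseteq P^{2k-1}(q_k,r_k)$ and $\lambda_{2k-2}<\nu_k<\lambda_{2k-1}$. Let $M_{2k}=\ult(M_{2k-2},E_{2k-1})$. Then $(\nu_k,B_k)\in i_{2k-2,2k}(C)\subseteq i_{2k-2,2k}(Y)$. So $(\nu_k,B_k)\in Q^{2k}(q_k,\alpha_k)$ for some
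\begin{equation}\label{even}
\alpha_k<\pi^{2k}_{q_l,e}\big(i_{2l,2k}(\alpha_l)\big).
\end{equation}

This ends round $k$. The bounds on $\mu$ and $\nu_l$ show that the tree is still nice and above $\beta$. Make all choices by a fixed wellordering. Round $k$ then depends only on $z\re k$, so the first $n$ extenders depend only on $z\re n$. They form $\Phi(z\re n)$.

Suppose $y\ne s(z)$. The tree $\bigcup_nR_{(z\re n,y\re n)}$ has a rank function. By (\ref{odd}), the images of the $r_k$ with $t_k\subset y$ form an infinite branch through the image of this tree in the direct limit along $b_y$. So $b_y$ is illfounded.

Now let $y=s(z)$. The tower of measures along $(z,y)$ is wellfounded. If the even branch were wellfounded, the image of this tower would have a wellfounded limit over the direct limit model. By (\ref{even}), the images of the $\alpha_k$ with $t_k\subset y$ give an infinite descending sequence in that limit. So the even branch is illfounded.

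Only $b_{s(z)}$ is left, and it is wellfounded by Theorem A.
\end{proof}

\section{How to keep a secret}

Suppose that we are shown a bounded amount of information about $s$ and each $z\re n$. The next theorem says that we may learn nothing at all about $s(z)$.

\begin{theorem}\label{secret}
Let $\gamma<\Omega$. Suppose that for each $s\in\cH$, with domain $\xi^\omega$ say, we are given a coloring $c_s:\xi^{<\omega}\to\gamma$. Then there is an $x\in\gamma^\omega$ such that for every $y\in2^\omega$:
\begin{itemize}
\item[$(*)$] there are $s\in\cH$ and $z$ with $s(z)=y$ and $c_s(z\re n)=x(n)$ for all $n$.
\end{itemize}
\end{theorem}

The proof is a diagonal argument, of the kind used to show that there is no largest self-dual Lipschitz degree. If every $x$ excluded some $y$, we would arrange for $s(z)$ to be the value excluded by the colors of $z$. To make the choice of excluded values homogeneously Suslin we pass to a generic extension.

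\begin{proof}
It is enough to prove, for all $\gamma$ and all colorings, that some $x$ satisfies $(*)$ for a nonempty perfect set of $y$. Indeed, apply this weaker statement to the colorings
$$c'_s(p)=\seq{c_{\varphi\circ s}(p)\mid\varphi:2^\omega\to2^\omega\text{ continuous}},$$
which still use fewer than $\Omega$ colors. We obtain $x'$ and a perfect set. Take a continuous $\varphi$ mapping that set onto $2^\omega$, and let $x(n)=x'(n)(\varphi)$. If $s,z$ witness $(*)$ for $c'$, $x'$ and $y$, then $\varphi\circ s,z$ witness it for $c$, $x$ and $\varphi(y)$.

\smallskip\noindent
$\bullet$ {\bf The tree $\cU$.}
For infinite $\xi<\Omega$ there are fewer than $\Omega$ subsets of $\xi^\omega$. So we can fix a cardinal $\beta(\xi)$, with $|\xi^\omega|<\beta(\xi)<\Omega$, such that every subset of $\xi^\omega$ that is $\beta(\xi)$-homogeneously Suslin in $V_\Omega$ belongs to $\Hom(\xi)$. Call a system $\vec m\in V_\Omega$ on $\xi$ {\em good\/} if its measures are $\beta(\xi)$-complete.

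To a good system we attach two trees. For each $z$ whose tower is illfounded, choose sets $X^z_n\in m_{z\re n}$ through which no sequence passes. Put $(p,r)\in R^1(\vec m)$ if $r\re n\in X^z_n$ for all $n\le|p|$ and all such $z$ extending $p\re n$. By completeness $R^1(\vec m)_p\in m_p$. Thus $R^1(\vec m)$ is homogeneous via $\vec m$, and it projects to the set of $z$ with a wellfounded tower. That set is therefore in $\Hom(\xi)$. Let $R^0(\vec m)$ be the Martin--Solovay tree, which searches for a $z$ and for ordinals below $\Omega$ witnessing that the tower along $z$ is illfounded. It projects to the complementary set.

For $z\in\xi^\omega$ let $(z)_k(n)=z(2^k(2n+1))$. Define $s_{\vec m}\in\cH$ by
$$s_{\vec m}(z)(k)=i\iff(z)_k\in\proj(R^i(\vec m)).$$
Let $\cU$ be the natural tree on $\gamma\times2\times V_\Omega$ whose branches consist of an $x\in\gamma^\omega$, a $y\in2^\omega$, and a sequence listing
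\begin{enumerate}
\item a good system $\vec m$, on some $\xi$, as its first entry;
\item a $z\in\xi^\omega$ such that $c_{s_{\vec m}}(z\re n)=x(n)$ for all $n$;
\item for each $k$, a witness that $(z)_k\in\proj(R^{y(k)}(\vec m))$.
\end{enumerate}
We write $\proj(\cU)$ for the projection to the first two coordinates. In $V$, every $(x,y)\in\proj(\cU)$ satisfies $(*)$.

Collapse $\gamma$ to be countable, and then apply Theorem C at $\Omega$, which remains Woodin. This gives an extension $V[G]$, by a poset of some infinite size $\alpha<\Omega$, in which $\gamma$ is countable and $\cU$ is $\beta$-absolutely complemented for all $\beta<\Omega$. For each $\beta$, a Skolem hull cuts the two complementing trees down to size less than $\Omega$. Hence $\proj(\cU)^{V[G]}$ is universally Baire in $V_\Omega[G]$, which is a model of ZFC with a proper class of Woodin cardinals.

\begin{claim}
In $V[G]$ there is an $x$ such that $(x,y)\in\proj(\cU)$ for all $y\in2^\omega$.
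\end{claim}

\begin{proof}
Work in $V[G]$ and suppose not. By Theorem D in $V_\Omega[G]$, there is a function $d:\gamma^\omega\to2^\omega$ such that $(x,d(x))\notin\proj(\cU)$ for all $x$, and such that each set $\{x\mid d(x)(k)=1\}$ is $\beta(\alpha)$-homogeneously Suslin. Here $\beta(\alpha)$ is the cardinal fixed in $V$. Fix systems $\seq{u^k_p\mid p\in\gamma^{<\omega}}$ witnessing this. We may assume that all their measures are on finite powers of one ordinal $K<\Omega$.

By the L\'evy--Solovay theorem, each $u^k_p$ is generated by a $\beta(\alpha)$-complete measure of $V$, with which we identify it. Moreover the maps between the ultrapowers act on ordinals as they do in $V$. By the chain condition, these countably many measures lie in a set $J\in V$ of size at most $\alpha$ in $V$, consisting of $\beta(\alpha)$-complete measures on finite powers of $K$.

In $V$, define a good system $\vec m$ on $\alpha$ by recursion. Let $m_\emptyset$ be the trivial measure. Let $\seq{m_{p^\frown\seq i}\mid i<\alpha}$ list, possibly with repetitions, the members of $J$ on $K^{|p|+1}$ that project to $m_p$, together with the image of $m_p$ under $r\mapsto r^\frown\seq0$.

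Back in $V[G]$, for each $k$ and $x$ choose least indices successively to get $z^k_x\in\alpha^\omega$ with
$$m_{z^k_x\re n}=u^k_{x\re n}\qquad\text{for all }n .$$
Then $z^k_x(n)$ depends only on $k$ and $x\re(n+1)$. Define $z_x$ by $z_x(0)=0$ and $(z_x)_k=z^k_x$. Since $2^k(2n+1)\ge n+1$, the sequence $z_x\re n$ depends only on $x\re n$. We can therefore define an $x$ by the recursion
$$x(n)=c_{s_{\vec m}}(z_x\re n).$$
If $d(x)(k)=1$, the tower along $(z_x)_k$ is wellfounded. It concentrates on $R^1(\vec m)$, so $(z_x)_k\in\proj(R^1(\vec m))$. If $d(x)(k)=0$, the tower is illfounded, and this is witnessed in $V_\Omega[G]$, so $(z_x)_k\in\proj(R^0(\vec m))$. Thus $\vec m$ and $z_x$ show that $(x,d(x))\in\proj(\cU)$, contrary to the choice of $d$.
\end{proof}

\noindent
$\bullet$ {\bf Returning to $V$.}
Fix $x$ as in the Claim. In $V[G]$, let $\cU^*$ be a tree that complements $\cU$ in Cohen extensions. It has no branch with first coordinate $x$, and by absoluteness it acquires none. So if $y$ is a Cohen real over $V[G]$, then $(x,y)\in\proj(\cU)$. Fix a name for a branch of $\cU$ witnessing this. Below any Cohen condition there are two conditions deciding initial segments of this branch with incompatible second coordinates. Repeating this, we obtain in $V[G]$ nodes $\tau_t\in\cU$, for $t\in2^{<\omega}$, such that
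\begin{enumerate}
\item $\tau_{t^\frown\seq0}$ and $\tau_{t^\frown\seq1}$ properly extend $\tau_t$ and have incompatible second coordinates;
\item the first coordinates of all the $\tau_t$ are compatible with one another.
\end{enumerate}
The tree of finite approximations to such an assignment belongs to $V$ and is illfounded in $V[G]$. So there is such an assignment in $V$. Along the branches of $2^{<\omega}$ it gives branches of $\cU$ that share their first coordinate, and whose second coordinates form a perfect set. This is what we needed.
\end{proof}

\section{The extender $F$}

We now prove Theorem \ref{main}. Fix $A\subseteq2^\omega$, let $D=2^\omega\setminus A$, and fix a wellordering of $2^\omega$.

Since $\Omega$ is Woodin, there is $\kappa<\Omega$ such that for every $\lambda<\Omega$ there is an extender embedding $j:V\to M$ with
\begin{equation}\label{strong}
\crit(j)=\kappa,\quad j(\kappa)>\lambda,\quad V_\lambda\subseteq M,\quad j(\cH)\cap V_\lambda=\cH\cap V_\lambda .
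\end{equation}
For each $s\in\cH\cap V_\kappa$ let $\Phi_s$ be a family above $\kappa$ as in Theorem \ref{family}. From now on $\Phi$ denotes the function $s\mapsto\Phi_s$. Lemma \ref{uniform}, applied to the family $(p,w)\mapsto\Phi_s(p)$, gives the following.

\begin{itemize}
\item[$(\dagger)$] Let $s\in\cH\cap V_\kappa$ have domain $\xi^\omega$, and let $S\in V_\kappa$ be a tree on some $\xi\times K$. Let $b$ be a branch of $T$ different from $b_{s(z)}$ for all $z\in\proj(S)$. Then there is $\alpha:S\to\On$ such that
$$i^b_{p,p'}(\alpha(p,w))>\alpha(p',w')$$
whenever $(p',w')\in S$ properly extends $(p,w)$. The embeddings are those of $\Phi_s$.
\end{itemize}
The conclusion concerns only finite sequences. In an ultrapower it can therefore be applied along branches of $S$ that lie outside the ultrapower.

\medskip\noindent
$\bullet$ {\bf Types.}
Let $j$ be as in (\ref{strong}), with $\lambda>\kappa$ inaccessible, and let $x\in V_\lambda$. Put
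\begin{align*}
\tp_j(x)&=\{(u,X)\mid u\in V_{\kappa+\omega},\ X\subseteq V_\kappa,\ (x,u)\in j(X)\},\\
H_j(x)&=\{j(f)(x,u)\mid f:V_\kappa\times V_\kappa\to V,\ u\in V_{\kappa+\omega}\}.
\end{align*}
There are at most $\chi=|V_{\kappa+\omega+1}|$ types, whatever $j$ and $\lambda$ may be. The class $H_j(x)$ is an elementary submodel of $M$ containing $x$, the range of $j$, and all of $V_{\kappa+\omega}$. If $\tp_j(x)=\tp_{j'}(x')$, then by \L o\'s's theorem
\begin{equation}\label{iso}
j(f)(x,u)\longmapsto j'(f)(x',u)
\end{equation}
is an isomorphism from $H_j(x)$ onto $H_{j'}(x')$. It sends $x$ to $x'$, carries $j$ to $j'$, and is the identity on $V_{\kappa+\omega}$.

\medskip\noindent
$\bullet$ {\bf The colorings.}
Let $s\in\cH$ have domain $\xi^\omega$. For each $v\in2^\omega$ choose a tree $S^s_v\in V_\Omega$ with
$$\proj(S^s_v)=\{z\mid s(z)\ne v\},$$
homogeneous via a system $\seq{m^{s,v}_p\mid p\in\xi^{<\omega}}\in V_\Omega$ of $\chi^+$-complete measures. Let $\vec S^s=\seq{S^s_v\mid v\in2^\omega}$. Choose an inaccessible $\lambda\in(\kappa,\Omega)$ such that $s$ and all these objects lie in $V_\lambda$, and choose $j_s:V\to M_s$ as in (\ref{strong}) for this $\lambda$. Note that $s\in j_s(\cH\cap V_\kappa)$, so $j_s(\Phi)_s$ is defined.

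For $p\in\xi^{<\omega}$ and finite $a\subseteq2^\omega$, let $\tau_s(p,a)$ be the value of
$$\tp_{j_s}\big(\seq{s,\vec S^s,p,\seq{w_v\mid v\in a}}\big)$$
for almost all $\seq{w_v\mid v\in a}$. Here ``almost all'' refers to the iterated product of the $m^{s,v}_p$, $v\in a$, ordered as in Lemma \ref{product}. The value exists because this product is $\chi^+$-complete.

Color $p$ by the function $a\mapsto\tau_s(p,a)$. As $s$ and $p$ vary, fewer than $\Omega$ colors occur. By Theorem \ref{secret} there are types $\tau_{n,a}$ such that, for every $y\in2^\omega$, there are $s_y\in\cH$ and $z_y$ with
$$s_y(z_y)=y\qquad\text{and}\qquad\tau_{s_y}(z_y\re n,a)=\tau_{n,a}\quad\text{for all }n\text{ and }a.$$

\begin{lemma}\label{realize}
Let $C\subseteq2^\omega$ be countable, let $y\notin C$, and put $s=s_y$ and $z=z_y$. There are $w_v$, for $v\in C$, such that $(z,w_v)\in[S^s_v]$ and such that, for all $n$ and all finite $a\subseteq C$, the point
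$$x_{n,a}=\seq{s,\vec S^s,z\re n,\seq{w_v\re n\mid v\in a}}$$
satisfies $\tp_{j_s}(x_{n,a})=\tau_{n,a}$.
\end{lemma}

\begin{proof}
For $v\in C$ we have $s(z)=y\ne v$, so the tower $\seq{m^{s,v}_{z\re n}\mid n<\go}$ is wellfounded. Let $X_{n,a}$ be the set of tuples in $\prod_{v\in a}(S^s_v)_{z\re n}$ that give the type $\tau_{n,a}$. It has measure one, so Lemma \ref{product} applies.
\end{proof}

Call a choice of $y$ and of the $w_v$ as in the lemma a {\em realization of $C$ with value $y$}. Every countable $C$ has a realization, simply because $C\ne2^\omega$.

\medskip\noindent
$\bullet$ {\bf The model $N$.}
Order the pairs $(n,a)$, with $n<\omega$ and $a\subseteq D$ finite, coordinatewise. Let $N_{n,a}$ be the transitive collapse of $H_{j_s}(x_{n,a})$, computed in any realization of a countable set containing $a$. By (\ref{iso}), this model, the embedding of $V$ into it, and the collapse of $x_{n,a}$ depend only on $\tau_{n,a}$.

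Suppose $(n,a)\le(n',a')$. In any realization of a countable set containing $a'$, the point $x_{n,a}$ is obtained from $x_{n',a'}$ by an operation of restriction, definable from $n$ and $a$. So $H_{j_s}(x_{n,a})\prec H_{j_s}(x_{n',a'})$, and the inclusion induces an elementary embedding $N_{n,a}\to N_{n',a'}$. The isomorphisms (\ref{iso}) commute with restriction, so this embedding does not depend on the realization. The embeddings commute with each other, since any finitely many of them can be computed in a single realization. They also commute with the embeddings from $V$, and are the identity on $V_{\kappa+\omega}$.

Let $N$ be the direct limit and $h:V\to N$ the induced embedding. For countable $C\subseteq D$, let $N_C\prec N$ be the union of the images of the $N_{n,a}$ with $a\subseteq C$. A realization of $C$ identifies this part of the system with a system of elementary submodels of $M_s$ under inclusion. It therefore gives an elementary embedding
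\begin{equation}\label{back}
\sigma:N_C\to M_s\qquad\text{with}\qquad\sigma\circ h=j_s .
\end{equation}
Every countable subset of $N$ is contained in some $N_C$. Hence $N$ is wellfounded, and we take it to be transitive.

We have $V_{\kappa+\omega}\subseteq N$ and $\crit(h)=\kappa$. Every element of $N$ is of the form $h(f)(x)$ with $x\in h(V_\kappa)$. Using a bijection between $\kappa$ and $V_\kappa$, we may take $x$ to be an ordinal below $h(\kappa)$. Thus $N=\ult(V,F)$, where $F$ is the $(\kappa,h(\kappa))$-extender derived from $h$, and $F$ is $\kappa+\omega$ strong.

\medskip\noindent
$\bullet$ {\bf The tree $\cS$.}
The points $x_{n,a}$ cohere under restriction. So their images in $N$ have the form
$$\seq{s^*,\vec S^*,p_n,\seq{w_{v,n}\mid v\in a}},$$
where $p_n\subset p_{n+1}$, and $w_{v,n}\subset w_{v,n+1}$ for $v\in D$. The following hold in $N$, since the corresponding statements hold in $M_s$ in every realization.
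\begin{enumerate}
\item $s^*\in h(\cH\cap V_\kappa)$, and $p_n$ is a sequence of length $n$ in the domain of $h(\Phi)_{s^*}$.
\item For $v\in D$, the tree $S^*_v$ belongs to $h(V_\kappa)$, and $s^*(z)\ne v$ for all $z\in\proj(S^*_v)$.
\item For $v\in D$ and each $n$, $(p_n,w_{v,n})\in S^*_v$.
\end{enumerate}
Let
$$\cS=\bigcup_{n<\omega}h(\Phi)_{s^*}(p_n).$$
This is a nice tree of length $\omega$ on $N$, above $h(\kappa)=\lh(F)$. It remains to determine its wellfounded branches.

\begin{claim}
The even branch, and every $b_v$ with $v\in D$, is illfounded in $\cS$.
\end{claim}

\begin{proof}
Let $v\in D$. Apply $(\dagger)$ inside $N$ to $s^*$, $S^*_v$ and $b_v$, obtaining a function $\alpha$. The ordinals $\alpha(p_n,w_{v,n})$ satisfy the inequalities (\ref{ill}) in $\cS$, so $b_v$ is illfounded. For the even branch, apply $(\dagger)$ in the same way to the tree of all $(p,w)$ with $w$ constantly $0$.
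\end{proof}

\begin{claim}
If $y\in A$, then $b_y$ is wellfounded in $\cS$.
\end{claim}

\begin{proof}
Suppose not, and take ordinals $\alpha_n$ satisfying the inequalities (\ref{ill}) for $b_y$ in $\cS$. The $n$th inequality is a statement true in $N$ of $h(\Phi)$, $s^*$, $p_{n+1}$, $\alpha_n$ and $\alpha_{n+1}$. Choose a countable $C\subseteq D$ such that all the $\alpha_n$ are in $N_C$. Since $y\notin D$, there is a realization of $C$ with value $y$. Let $s=s_y$ and $z=z_y$, and let $\sigma$ be as in (\ref{back}). Then $\sigma(s^*)=s$ and $\sigma(p_n)=z\re n$. So the ordinals $\sigma(\alpha_n)$ show that $b_y$ is illfounded in the tree $j_s(\Phi)_s(z)$ on $M_s$.

On the other hand $z\in M_s$ and $s(z)=y$. By the choice of $\Phi$ and the elementarity of $j_s$, the model $M_s$ satisfies that $b_y$ is wellfounded in that tree. As $M_s$ is transitive, the branch really is wellfounded, a contradiction.
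\end{proof}

The two claims complete the proof of Theorem \ref{main}.

\end{document}
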